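\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sT}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\title[Central limit theorems for nodal domains]{Near-critical points and central limit theorems for\\ the number of nodal domains of random spherical harmonics}
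\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of nodal domains of a Gaussian spherical harmonic of degree $n$ on $\mathbb S^d$ satisfies a central limit theorem, with a polynomial rate, in every dimension $d\ge4$. Its variance is at least $n^{d-o(1)}$. For $d\ge22$ we prove the matching upper bound, so that the variance has the exponent suggested by the percolation heuristics of Bogomolny and Schmit.

The proofs require no information on the percolation of the nodal domains. Their main step is an interpolation theorem: the local germs of the field at its near-critical zeros are almost orthogonal, even when the number of these points is close to the dimension of the eigenspace. Dimensions two and three are not covered.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic problem on the geometry of a Gaussian field is to decide which of its functionals have Gaussian fluctuations. For local functionals, that is, integrals of a function of the field and of its derivatives, the Wiener chaos expansion is effective even when the spectral measure is singular, see e.g. \cite{Gas25,GPS26,Gro26,Mai26}. Much less is known about topological functionals. This paper is devoted to the most classical one, the number of nodal domains of a random Laplace eigenfunction.

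Fix $d\ge4$. Let $V_n$ be the space of real spherical harmonics of degree $n$ on $\mathbb S^d$, and let $X_n$ be the rotation invariant centered Gaussian element of $V_n$ with unit pointwise variance. A \emph{nodal domain} of a function $f$ is a connected component of $\{f\ne0\}$. We study
\[
F_n:=\#\{\text{nodal domains of }X_n\},\qquad
\widetilde F_n:=\frac{F_n-\E[F_n]}{\sqrt{\Var(F_n)}},\qquad n\to\infty .
\]
Almost surely, $F_n-1$ is the number of components of the zero set. Courant's theorem gives $F_n\le Cn^d$, and Nazarov and Sodin \cite{NS09,NS16} proved that $F_n/n^d$ converges in mean to a positive constant. We ask whether $\widetilde F_n$ is asymptotically Gaussian, and how large $\Var(F_n)$ is.

\medskip\noindent\textbf{Some notation.}
We write $a_n\lesssim b_n$ if $a_n\le Cb_n$ for all large $n$, and $a_n\asymp b_n$ if also $b_n\lesssim a_n$. We set $\ell:=\log n$ and $A:=100d$. A quantity is \emph{negligible} if it is $O(n^{-B})$ for every $B$. An event holds \emph{with high probability} (w.h.p.) if it fails with probability $O(n^{-A})$. Constants, including the exponent in $\ell^C$, may depend on all fixed parameters. The only exception is the constant in $n^{C\eps}$, which depends on $d$ alone. We denote by $N$ a standard Gaussian variable and by $W_2$ the quadratic Wasserstein distance.

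\subsection{Motivations}

Our first motivation comes from quantum chaos. At the scale of the wavelength, $X_n$ converges to \textbf{Berry's random wave model} \cite{Ber77}. Bogomolny and Schmit \cite{BS02} proposed to describe the nodal domains of the planar model as clusters of independent percolation. This suggests a variance of the order of the volume, and Gaussian fluctuations. Nazarov and Sodin \cite{NS20} state the variance prediction on $\mathbb S^2$ as $n^{2-\eps}<\Var(F_n)<n^{2+\eps}$. The comparison is delicate in any dimension: there are about $n^d$ cells of the size of a wavelength, but only $\dim V_n\asymp n^{d-1}$ independent random variables.

The second motivation is the recent work of Maini \cite{Mai26}, where Gaussian convergence in a fixed chaos is characterized by \textbf{spectral delocalization}. One of its applications is a CLT for every nonlinear functional $\int\varphi(X(x))\psi(x/T)\,dx$ of a random wave. It is natural to ask whether this Gaussian behavior persists for non-local functionals. The criterion cannot be applied to $F_n$, because its chaos kernels are unknown and infinitely many of them have to be controlled at once. In a fixed chaos, however, Gaussian convergence is also equivalent to the smallness of the second derivative in operator norm \cite{NPR09}. We establish this form of delocalization for a smooth approximation of the whole functional.

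\subsection{Main results and interpretation}

\begin{theorem}[Central limit theorem]\label{thm:clt}
For every $d\ge4$ we have $\widetilde F_n\overset{\rm law}{\rightarrow}N$. More precisely,
\[
W_2\bigl(\widetilde F_n,N\bigr)\lesssim n^{-1/15}.
\]
\end{theorem}

\begin{theorem}[Variance]\label{thm:var}
Let $\eps>0$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $d\ge4$, then $n^{d-\eps}\lesssim\Var(F_n)\lesssim n^{d+1+\eps}$.
\item If $d\ge22$, then $n^{d-\eps}\lesssim\Var(F_n)\lesssim n^{d+\eps}$.
\end{enumerate}
\end{theorem}

Let us describe the mechanism informally, ignoring factors $n^\eps$. Write $X_n=X_0+\eta Y$, where $Y$ is an independent harmonic and $\eta$ is small. Given $X_0$, the nodal topology depends on $Y$ only near the points where $X_0$ and its rescaled gradient are $O(\eta)$. There are about $\eta n^d$ such points.

\medskip\noindent\textbf{Interpolation.} The germs of $Y$ at any $\eta^{-(d-1)/2}$ of these points have a covariance comparable to that of independent germs. If $\eta<1/n$, this holds for all the points together (Theorem \ref{thm:interp}). The threshold $1/n$ is optimal, by a dimension count.

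\medskip\noindent\textbf{Delocalization.} A nodal domain only depends on the germs that it touches, and each germ is touched by few domains. Together with interpolation, this bounds the Hessian of the smoothed count by $n/\eta$ in operator norm, once the largest domains are removed. For $d\ge4$ one can choose $\eta$ so that both this bound and the number of removed domains are much smaller than the standard deviation.

\begin{remark}
We do not settle the cases $d=2,3$. The assumption $d\ge4$ is needed in the choice of $\eta$ just described, and again in Lemma \ref{lem:explore}. We also do not determine the exponent of the variance for $4\le d\le21$.
\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:previous} discusses earlier work and an application to topological types. Section \ref{sec:prelim} collects the analytic and probabilistic tools. The interpolation theorem and the general Gaussian approximation, Theorem \ref{thm:main}, are stated in Section \ref{sec:general}. They are proved in Section \ref{sec:proofs}, together with Theorems \ref{thm:clt} and \ref{thm:var}. The appendices contain the proofs of the auxiliary lemmas.

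\section{Consequences for nodal domains: previous results and applications}\label{sec:previous}

\subsection{Variance bounds and limit theorems}
On $\mathbb S^2$, Nazarov and Sodin \cite{NS09,NS20} proved $n^{c}\lesssim\Var(F_n)\lesssim n^{4-2/15}$ with a small $c>0$. For Berry's model in a cube of side $T$ in $\R^d$, Beliaev, McAuley and Muirhead \cite{BMM23} bounded the variance of the component count by $T^{(3d+1)/2}$, and left the validity of a CLT as an open question. In the plane they obtained the lower bound $T^3$ at many non-zero levels \cite{BMM22}. That argument does not apply to the nodal level.

CLTs for component counts were proved under fast decay of correlations in \cite{BMM24,HL24}, for integrable covariances in \cite{McA26}, and for the lattice Gaussian free field in \cite{MM25}. All these fields have a spectral density. To the best of our knowledge, Theorem \ref{thm:clt} is the first CLT for the number of nodal domains of an exact Laplace eigenfunction on a manifold.

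\subsection{Domains of a given topological type}
A \emph{weight} is a function $\varphi$ with values in $[0,1]$, defined on open sets and invariant under homeomorphisms. We set
\[
F_n^\varphi:=\sum_{\cC\text{ nodal domain of }X_n}\varphi(\cC).
\]
Laws of large numbers for counts of this kind go back to Sarnak and Wigman \cite{SW19}. The following statement is an immediate consequence of Theorem \ref{thm:main}.

\begin{corollary}
Let $d\ge4$. If $\Var(F_n^\varphi)\gtrsim n^{d-1/4}$, then $\widetilde F_n^\varphi\overset{\rm law}{\rightarrow}N$.
\end{corollary}

\subsection{Origin of the methods}
The splitting $X_0+\eta Y$ and the reduction to near-critical points are due to \cite{NS20}. There, $\eta$ is so small that only $n^\eps$ points appear, and the values of $Y$ at these points are essentially independent. We need up to $n^{d-1-\eps}$ points. To handle them we adapt Maurey's sampling argument from the theory of restricted isometries \cite{RV08,HR17} to a sampling set which is produced by the field itself.

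The cancellation inside a domain (Lemma \ref{lem:tilt}) is a Gaussian form of the argument of Aizenman, Kesten and Newman \cite{AKN87}. The marks in Lemma \ref{lem:marks} are a version of the ghost field of percolation theory, see e.g. \cite{Hut20}. Bounding chaos coefficients through an exploration is an idea of Schramm and Steif \cite{SS10}, and the exponent $d/(d-1)$ in Lemma \ref{lem:explore} is that of \cite{FS17}. Lemma \ref{lem:complexity} uses polynomial approximation in the manner of Yomdin, compare \cite{LS19}. We claim no novelty for Lemma \ref{lem:gauss}, a variant of the second order Poincar\'e inequality \cite{Cha09,NPR09} obtained by martingale embedding.

\section{Preliminaries}\label{sec:prelim}

The lemmas of this section are proved in Appendix \ref{app:lemmas}.

\subsection{The eigenspace and its local subspaces}
We dilate the sphere to $M:=\{x\in\R^{d+1}:|x|=n\}$ and write $X,V,F$ for $X_n,V_n,F_n$. Since $h(-x)=\pm h(x)$ on $V$, we let $\rho(x,y)$ be the geodesic distance from $x$ to $\{y,-y\}$. All distances, and the closed balls $B(x,r)$, refer to $\rho$. We fix a maximal $1$-separated set $Z\subset M$.

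A \emph{$D$-partition} consists of the Voronoi cells of a maximal $D$-separated set. Two cells are \emph{adjacent} if their distance is at most $D$. Each cell is adjacent to $O(1)$ cells, and two adjacent cells lie in a ball of radius $4D$.

We give $V$ the norm $\|h\|^2=\frac{\dim V}{\Vol M}\int_Mh^2\asymp n^{-1}\int_Mh^2$. Then $X$ is a standard Gaussian vector of $V$. Let $k_x\in V$ represent evaluation at $x$, so that $K(x,y):=\langle k_x,k_y\rangle$ is the covariance and $\|k_x\|=1$. We use the following classical facts:
\begin{align}
|K(x,y)|&\lesssim(1+\rho(x,y))^{-(d-1)/2},\label{eq:decay}\\
\int_{B(x,D)}h^2&\lesssim D\,\|h\|^2,\qquad h\in V,\ D\ge1.\label{eq:sogge}
\end{align}
See \cite[Section 7.33]{Sze75} and \cite[(4.1)]{Sog16}. By elliptic regularity, $\|h\|_{C^k(B(x,1))}^2\lesssim\int_{B(x,2)}h^2$ on $V$. Hence \eqref{eq:decay} holds for all derivatives of $K$, and $\PP(\|X\|_{C^k(M)}>\ell)$ is negligible for each $k$. Finally, by the Mehler--Heine formula \cite[Section 8.1]{Sze75}, in normal coordinates $K$ converges locally, with all derivatives, to the covariance $j(|x-y|)$ of Berry's model. Here $j(|\cdot|)$ is the Fourier transform of the uniform probability on $\mathbb S^{d-1}$.

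In polar coordinates $(r,\omega)$ around $x$, the space $V$ is spanned by products of a function of $r$ and a spherical harmonic in $\omega$. Let $V_x^J$ be the span of the products whose angular degree is less than $J$, and let $P_x^J$ be the orthogonal projection onto it. Note that $k_x\in V_x^1$.

\begin{lemma}\label{lem:local}
For $1\le J\le n$ and $h\in V$:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\dim V_x^J\lesssim J^{d-1}$ and $\|P_x^Jh\|^2\lesssim J^{-1}\int_{B(x,CJ)}h^2$;
\item $\|h-P_x^Jh\|_{C^k(B(x,J/7))}\lesssim2^{-J}\|h\|$ for every fixed $k$;
\item $\|P_x^JP_y^J\|_\op\lesssim J^{2d}(1+\rho(x,y))^{-(d-1)/2}$.
\end{enumerate}
\end{lemma}

\subsection{Stability of nodal domains}
We write $|f|_1:=|f|+|\nabla f|$.

\begin{lemma}\label{lem:smallball}
Fix $r\in(0,1]$ and $c>0$. Let $U_1,\dots,U_p$ be balls of radius $r$. Assume that the covariance matrix of $(X(x_i),\nabla X(x_i))_{i\le p}$ is at least $c\,\mathrm{Id}$ whenever $x_i\in2U_i$. Then, for $0<\beta<r$ and $s\in[\frac12,1]$,
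\[
\PP\Bigl(\|sX\|_{C^2}\le\ell,\ \min_{U_i}|sX|_1\le\beta\text{ for all }i\Bigr)\le(C\beta\ell^{d+1})^p ,
\]
with $C$ independent of $p$. For large $n$, the assumption holds if $p=1$, if $p=2$ and $\rho(2U_1,2U_2)\ge r$, and for any fixed $p$ if the balls are far enough apart.
\end{lemma}

\begin{lemma}\label{lem:isotopy}
Let $f,g$ be smooth on $M$ and $f_t=f+t(g-f)$. Assume that $|\nabla f_t|\ge b>0$ at all zeros of $f_t$, $t\in[0,1]$. Then there is a flow on $M$, with speed at most $2|g-f|/b$, whose time one map sends the nodal domains of $f$ onto those of $g$. If $|g-f|<|\nabla f_t|$ at all these zeros, the speed can also be taken at most $1$.
\end{lemma}

\begin{lemma}\label{lem:complexity}
Let $r\ge1$, and assume that $|f|_1\ge\beta$ and $\|f\|_{C^k}\le a$ on $B(x,r+2)$. Then at most $C_kr^d(1+a/\beta)^{d/k}$ components of $\{f\ne0\}\cap B(x,r+2)$ meet $B(x,r)$.
\end{lemma}

\subsection{Gaussian smoothing and normal approximation}
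For $0<\tau\le1$ we write
\begin{equation}\label{eq:split}
X=X_0+\tau Y,
\end{equation}
where $Y$ is a standard Gaussian vector of $V$ and $X_0$ is independent of $Y$, with covariance $(1-\tau^2)\mathrm{Id}$. For a bounded $G:V\to\R$ set $\sT_\tau G(f):=\E[G(f+\tau Y)]$. Then
\begin{equation}\label{eq:deriv}
\tau^q\,\nabla^q\sT_\tau G(X_0)=\E\bigl[G(X)\,\wick{Y^{\otimes q}}\,\big|\,X_0\bigr],
\end{equation}
where the colons denote the Wick product. Let $H_q$ be the Hermite polynomials and $H_q(x;v):=v^{q/2}H_q(x/\sqrt v)$. We have $\langle\wick{Y^{\otimes q}},h^{\otimes q}\rangle=H_q(\langle Y,h\rangle;\|h\|^2)$. Conditioning this variable on $PY$, for an orthogonal projection $P$, replaces $h$ by $Ph$.

Set $a_q(G,\tau):=\E\|\nabla^q\sT_\tau G(X_0)\|^2$, with the Hilbert--Schmidt norm. By \eqref{eq:deriv} and Bessel's inequality, $\tau^{2q}a_q\le q!\,\E[G(X)^2]$. By It\^o's formula, the derivative of $a_q$ with respect to $\tau^2$ is $-a_{q+1}$. Thus $a_q$ is non-increasing in $\tau$, and Taylor's formula gives
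\begin{equation}\label{eq:energy}
\E\bigl|G(X)-\sT_\tau G(X_0)\bigr|^2=\int_0^\tau2s\,a_1(G,s)\,ds\ \ge\ \int_0^\tau s^5a_3(G,s)\,ds .
\end{equation}
For $\tau=1$ the left side is $\Var(G(X))$, and equality holds if the first and second chaoses of $G(X)$ vanish.

\begin{lemma}\label{lem:gauss}
Let $\Phi:V\to\R$ be smooth with bounded derivatives. Put $\sigma^2=\Var(\Phi(X_0))$ and $\delta^2=\E\|\nabla^2\Phi(X_0)\|_\op^2$. Then
\[
W_2\bigl(\Phi(X_0)-\E[\Phi(X_0)],\,\sigma N\bigr)^2\le3\delta\sigma .
\]
\end{lemma}

\section{Main result in the general setting}\label{sec:general}

Fix small $\kappa,\eps>0$. We use the splitting \eqref{eq:split} and a second parameter $\eta$, in the range
\[
n^{-10d}\le\tau\le\eta\le n^{-\kappa}.
\]
All estimates are uniform in this range. For $z\in Z$ let $\beta_z(f):=\min_{B(z,1)}|f|_1$, and define the near-critical sets
\[
S_0:=\{z\in Z:\beta_z(X_0)\le\eta\ell^2\}\ \subset\ S:=\{z\in Z:\beta_z(X_0)\le\eta\ell^5\}.
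\]
By Lemma \ref{lem:smallball},
\begin{equation}\label{eq:sizeS}
\E|S|\le\ell^C\eta n^d.
\end{equation}
Given subspaces $E_i\subset V$, we call a set $I$ of indices \emph{free} if
\[
\tfrac12\sum_{i\in I}\|u_i\|^2\le\Bigl\|\sum_{i\in I}u_i\Bigr\|^2\le2\sum_{i\in I}\|u_i\|^2\qquad\text{for all }u_i\in E_i.
\]

\begin{theorem}[Interpolation at near-critical points]\label{thm:interp}
W.h.p. there are balls $B_i=B(x_i,r_i)$, determined by $X_0$ and called \emph{blocks}, with the following properties. Here $E_i:=V_{x_i}^{\lceil7r_i\rceil}$, and $P_i$ is the projection onto $E_i$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item We have $x_i\in S$, $\ell^3\le r_i\le\ell^C$, and $\rho(x_i,x_j)>r_i^{4d}$ for $i\ne j$. Every ball $B(z,\ell^3)$, $z\in S$, lies in a block, and every block contains $O(1)$ points of $S$.
\item Every set of at most $n^{-\eps}\eta^{-(d-1)/2}$ blocks is free. If $\eta\le n^{-1-\eps}$, every set of blocks is free.
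\item $\sum_i\|P_ih\|^2\le n^\eps(1+\eta n)\|h\|^2$ for all $h\in V$.
\end{enumerate}
\end{theorem}

We write $E_I:=\sum_{i\in I}E_i$, and $P_I$ for the projection onto $E_I$. If $I$ is free and $u_i\in E_i$, then inverting the Gram operator $(P_iP_j)_{i,j\in I}$ gives a unique $h_I\in E_I$ such that
\begin{equation}\label{eq:hI}
P_ih_I=u_i\quad(i\in I),\qquad\text{and it satisfies}\qquad\|h_I\|^2\le2\sum_{i\in I}\|u_i\|^2.
\end{equation}
If $u_i=P_ih$, then $h_I=P_Ih$.

The next definition isolates what we use about nodal domains.

\begin{definition}[Cluster sums]
Given $X_0$ and its blocks, a \emph{cluster sum} is a function $\Sigma=\sum_{I\ne\emptyset}\nu_I$ of $y=(y_i)\in\prod_iE_i$, where $\nu_I\ge0$ depends only on $(y_i)_{i\in I}$ and
\begin{equation}\label{eq:overlap}
\sum_{I\ni i}\nu_I(y)\le n^\eps\qquad\text{for all $i$ and all $y$}.
\end{equation}
Its \emph{index sets} are the $I$ with $\nu_I\not\equiv0$. Its \emph{order} is their largest cardinality, and its \emph{mass} is $\fm:=\sup_y\Sigma(y)\le n^\eps|S|$. We view $\Sigma$ as a random variable by setting $y_i=P_iY$.
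\end{definition}

\begin{proposition}\label{prop:repr}
For every weight $\varphi$, w.h.p. $F^\varphi=c(X_0)+\Sigma$, where $0\le c(X_0)\le Cn^d$ and $\Sigma$ is a cluster sum.
\end{proposition}

\begin{proposition}\label{prop:chaos}
Let $\Sigma$ be a cluster sum of order $m$ and mass $\fm$, whose index sets are free. Let $T_q:=\E[\Sigma\,\wick{Y^{\otimes q}}\,|\,X_0]$. Then, for every $D\ge1$,
\[
\|T_1\|^2\le n^{C\eps}(1+\eta n)\,\fm,\qquad
\|T_2\|_\op\le n^{C\eps}(1+\eta n),\qquad
\|T_3\|^2\le n^{C\eps}\bigl(D\fm+|S|\,m^4D^{-(d-4)/2}\bigr).
\]
\end{proposition}

\begin{remark}\label{rem:errors}
When the blocks do not exist we set $c=\Sigma=0$. If $|G|\le Cn^d$ and $G(X)=c(X_0)+\Sigma$ w.h.p., then the two sides differ by $O(n^{d+1-A/2})$ in $L^2$. By \eqref{eq:deriv} and Bessel's inequality, the same holds for $\tau^q\nabla^q\sT_\tau G(X_0)$ and $T_q$. This error is $O(n^{-18d})$ even after division by $\tau^3$, and we omit it below.
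\end{remark}

Combining these estimates with Lemma \ref{lem:gauss}, we obtain our general result.

\begin{theorem}[Gaussian approximation]\label{thm:main}
Let $d\ge4$ and $\eps>0$. Uniformly over the weights $\varphi$ for which $\Var(F_n^\varphi)>0$,
\[
W_2\bigl(\widetilde F_n^\varphi,N\bigr)\lesssim\Bigl(\frac{n^{d-2/7+\eps}}{\Var(F_n^\varphi)}\Bigr)^{1/4}.
\]
\end{theorem}

Theorem \ref{thm:clt} follows from Theorem \ref{thm:main} and the lower bound in Theorem \ref{thm:var}, since $\frac1{14}>\frac1{15}$.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of the interpolation theorem}
We can bound the probability that many given points lie in $S$ only if their germs are already known to be almost orthogonal. We therefore prove a self-improving statement, and conclude by adding the points of $S$ one at a time.

\begin{proof}[Proof of Theorem \ref{thm:interp}]
Set
\[
\theta:=\eta\ell^{d+7},\qquad R:=n^{\min(\eps,\kappa)/(2d)},\qquad D:=\min\{(\eta R)^{-1},2n\}.
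\]
Throughout the proof we work on the event $\|X_0\|_{C^2}\le\ell$.

\emph{Step 1: the blocks.}
By Lemma \ref{lem:smallball}, the probability that some ball of radius $R$ contains $p$ points of $S$, at mutual distances larger than a constant depending on $p$, is $O(n^d(R^d\theta)^p)$. Since $R^d\theta\le n^{-\kappa/3}$, there is a constant $q_0$ such that w.h.p.
\begin{equation}\label{eq:clump}
|S\cap B(x,R)|\le q_0\qquad\text{for all }x\in M.
\end{equation}
Start from the balls $B(z,\ell^3)$, $z\in S$. As long as there are two balls $B(x,r)$, $B(x',r')$ with $r'\le r$ and $\rho(x,x')\le r^{4d}$, replace them by $B(x,2r^{4d})$. A ball obtained from at most $2q_0$ initial balls has radius at most some $r_*=\ell^C<R$. By \eqref{eq:clump}, no ball is ever obtained from more than $q_0$ of them. This proves (i). By Lemma \ref{lem:local}(c), we also have
\begin{equation}\label{eq:close}
\|P_iP_j\|_\op\le\ell^{-1}\qquad(i\ne j).
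\end{equation}

\emph{Step 2: admissible sets.}
Put $Q_z:=P_z^{\lceil7r_*\rceil}$, so that $P_i\le Q_{x_i}$. Fix a ball of radius $5D$ centered on $Z$, and let $Z'$ be its intersection with $Z$. The failure probabilities in Steps 2--4 are negligible, so all these balls can be treated together. On $\bigoplus_{z\in Z'}Q_zV$ consider the operator $\mathcal A$ with entries
\[
\mathcal A_{zz'}:=Q_zQ_{z'}\mathbf 1_{\rho(z,z')>R},\qquad
\|\mathcal A_{zz'}\|_\op\le a(z,z'):=\ell^C\rho(z,z')^{-(d-1)/2}\mathbf 1_{\rho(z,z')>R}.
\]
Let $\mathcal A_\Lambda$ be its compression to $\Lambda\subset Z'$. Call $\Lambda$ \emph{admissible} if it satisfies \eqref{eq:clump} in place of $S$, and $\|\mathcal A_\Lambda\|_\op\le\frac12$. This is a deterministic property, inherited by subsets.

An admissible set of at least $j$ points contains $p=\lceil j/q_0\rceil$ points at mutual distances larger than $R$. For these points the Gram operator $(Q_zQ_{z'})$ is at least $\frac12$. By Lemma \ref{lem:local}(b), the vectors representing the value and the gradient at a point of $B(z,2)$ lie in $Q_zV$, up to a negligible error. So Lemma \ref{lem:smallball} applies, and the $p$ points all lie in $S$ with probability at most $\theta^p$. Hence, for every deterministic $O\subset Z'$ and $j\ge e^2q_0\theta|O|$,
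\begin{equation}\label{eq:spread}
\PP\bigl(S\cap O\text{ contains an admissible set of at least $j$ points}\bigr)\le\binom{|O|}{p}\theta^p\le e^{-j/q_0}.
\end{equation}
Apply this to balls with center in $Z'$ and dyadic radius $r$. Outside an event of negligible probability, every admissible $\Lambda\subset S$ has at most $C\theta r^d+\ell^2$ points in each of them. Summing over $r$, we get
\begin{equation}\label{eq:column}
\sum_{z'\in\Lambda}a(z,z')^2\le\ell^C\bigl(\theta D+R^{-(d-1)}\bigr)\le\mu^2:=\ell^{C'}/R\qquad\text{for all }z\in Z'.
\end{equation}

\emph{Step 3: large values lie in few small sets.}
Let $\mathcal U_m$ be the set of vectors $u=(u_z)$ with $\|u_z\|\le1$, whose support is admissible, satisfies \eqref{eq:column}, and has at most $m$ points. By Cauchy--Schwarz, $\|(\mathcal Au)_z\|\le\mu\sqrt m$. We also have
\begin{equation}\label{eq:l2}
\sum_{z\in Z'}\|(\mathcal Au)_z\|^2\le\ell^CDm .
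\end{equation}
Indeed, $\sum_{z\in Z'}\|Q_zh\|^2\le\ell^CD\|h\|^2$ by Lemma \ref{lem:local}(a) and \eqref{eq:sogge}. The vector $h=\sum u_{z'}$ has $\|h\|^2\le(q_0+1)m$ by admissibility, and $(\mathcal Au)_z$ differs from $Q_zh$ by at most $q_0$ terms $Q_zu_{z'}$. Applying the inequality to $h$ and to each $u_{z'}$ gives \eqref{eq:l2}.

Let $n^{-d}\le\lambda\le\mu\sqrt m$. We claim that there is a deterministic family $\mathcal O$ of subsets of $Z'$, with
\begin{equation}\label{eq:containers}
\log|\mathcal O|\le\ell^C\mu^2m/\lambda^2,\qquad|O|\le\ell^CDm/\lambda^2\quad(O\in\mathcal O),
\end{equation}
such that for every $u\in\mathcal U_m$ the set $\{z:\|(\mathcal Au)_z\|\ge\lambda\}$ lies in a member of $\mathcal O$.

Let $\mathcal A'$ be obtained from $\mathcal A$ by deleting the entries with $a(z,z')>10\mu^2/\lambda$. By \eqref{eq:column}, $\|(\mathcal Au-\mathcal A'u)_z\|\le\lambda/10$. Keep each coordinate of $u$ independently with probability $\pi:=\min(1,\ell^2\mu^2/\lambda^2)$, divide by $\pi$, and call the result $u'$. If $\pi<1$, then $(\mathcal A'u'-\mathcal A'u)_z$ is a sum of independent centered vectors, of norm at most $10\lambda/\ell^2$ and total variance at most $\lambda^2/\ell^2$. By Bernstein's inequality in Hilbert space \cite{Pin94}, its norm exceeds $\lambda/10$ with probability at most $2e^{-c\ell^2}$. So some realization has error at most $\lambda/10$ at every $z$, and at most $2\pi m$ non-zero coordinates. These coordinates lie in spaces of dimension at most $\ell^C$ and have norm at most $m$. Round them to precision $n^{-10d}$. We obtain a vector $u''$, in a deterministic set of cardinality $\exp(\ell^C\mu^2m/\lambda^2)$, with $\|(\mathcal A'u''-\mathcal Au)_z\|\le\lambda/3$ for all $z$. The set $O=\{z:\|(\mathcal A'u'')_z\|\ge2\lambda/3\}$ lies between the superlevel sets of $\|(\mathcal Au)_z\|$ at heights $\lambda$ and $\lambda/3$. Its size is bounded by \eqref{eq:l2}, which proves the claim.

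\emph{Step 4: self-improvement.}
Apply \eqref{eq:spread} to all $m$, all dyadic $\lambda$ and all $O\in\mathcal O$, with $j=\ell^C\mu^2m/\lambda^2$ and $C$ large. This is allowed by \eqref{eq:containers}, because $\theta D\le\ell^C\mu^2$. The union bound is negligible, because $\mu^2m/\lambda^2\ge1$. Thus, for every admissible $\Lambda\subset S$ and every $u\in\mathcal U_m$,
\[
\#\{z\in\Lambda:\|(\mathcal Au)_z\|\ge\lambda\}\le\ell^C\mu^2m/\lambda^2 .
\]
Summing over $\lambda$ gives $\|\mathcal A_\Lambda u\|^2\le\ell^C\mu^2m$ for such $u$ supported in $\Lambda$. A general unit vector splits, up to an error $n^{-1}$, into $O(\ell)$ pieces whose non-zero coordinates have comparable norms. Therefore
\[
\|\mathcal A_\Lambda\|_\op\le\ell^C\mu=o(1)\qquad\text{for every admissible }\Lambda\subset S.
\]
By \eqref{eq:column}, adding one point of $S\cap Z'$ to such a $\Lambda$ increases the norm by at most $\mu$, so the new set is admissible. By induction, $S\cap Z'$ is admissible and $\|\mathcal A_{S\cap Z'}\|_\op\le\ell^C\mu$.

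\emph{Step 5: conclusion.}
Fix a $D$-partition and split the off-diagonal part of $(P_iP_j)_{i,j\in I}$ in three. The pairs with $\rho(x_i,x_j)\le R$ give norm at most $q_0/\ell$, by \eqref{eq:clump} and \eqref{eq:close}. The other pairs in adjacent cells give $o(1)$, by Step 4. The remaining pairs give at most $|I|\ell^CD^{-(d-1)/2}$, and there are none if $D=2n$. This proves (ii).

The same argument shows that $\sum_{x_i\in\Delta}\|P_ih\|^2\le2\|h\|^2$ for each cell $\Delta$. If $D\ge n/20$ there are $O(1)$ cells, and (iii) follows. Otherwise let $x$ be the center of $\Delta$ and $J=\lceil14D\rceil$. By Lemma \ref{lem:local}(a),(b), $P_i(h-P_x^Jh)$ is negligible for $x_i\in\Delta$ and $\|h\|=1$. So, up to a negligible error, the sum is at most $4\|P_x^Jh\|^2\lesssim D^{-1}\int_{B(x,CD)}h^2$. Summing over the cells gives $O(n/D)=O(R\eta n)$, which proves (iii).
\end{proof}

\subsection{Proof of the estimates on cluster sums}

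\begin{proof}[Proof of Proposition \ref{prop:repr}]
Let $\Omega^-$ be a finite union of balls which contains $\bigcup_{z\in S_0}B(z,1)$, and whose closed $1$-neighborhood $\Omega$ lies in the union of the blocks. Unless otherwise stated we take the smallest choice. Let $\chi:M\to[0,1]$ be even and smooth, with derivatives bounded uniformly in $n$, equal to $1$ on $\Omega^-$ and supported in $\Omega$. Put $\Omega_i:=\Omega\cap B_i$, $\chi_i:=\chi\mathbf 1_{B_i}$ and
\[
g_y:=X_0+\tau\sum_i\chi_iy_i,\qquad y\in\prod_iE_i .
\]
Call the block $i$ \emph{regular} if $|g_y|_1\ge n^{-3A}$ and $\|g_y\|_{C^k}\le n$ on $B(x_i,r_i+2)$. This depends only on $y_i$. Fix $k$ so large that Lemma \ref{lem:complexity} then gives at most $n^\eps$ local components meeting $B_i$.

For a nodal domain $\cC$ of $g_y$ let $I(\cC):=\{i:\cC\cap\Omega_i\ne\emptyset\}$. If $j\notin I(\cC)$, then $\chi_j=0$ on $\overline\cC$, so $\cC$ remains a nodal domain when $y_j$ is changed. Hence
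\[
\nu_I(y):=\mathbf 1_{\{\text{all }i\in I\text{ are regular}\}}\sum_{\cC:\,I(\cC)=I}\varphi(\cC)
\]
defines a cluster sum. The domains with $I(\cC)=\emptyset$ are nodal domains of $X_0$, and we let $c(X_0)$ be their total weight.

It remains to compare $X$ with $g:=g_y$, $y_i=P_iY$. W.h.p. the $C^k$ norms of $X_0$ and $Y$ are at most $\ell$ and, by Lemma \ref{lem:smallball}, $|X|_1\ge n^{-2A}$ on $M$. By Lemma \ref{lem:local}(b), $g-X=-\tau(1-\chi)Y$ up to a negligible error in $C^k$. On $\Omega^-$ the difference $g-X$ and its gradient are negligible. Outside $\Omega^-$ we have $|X_0|_1>\eta\ell^2$, while $g$ and $X$ are within $O(\eta\ell)$ of $X_0$ in $C^1$. So all blocks are regular, and Lemma \ref{lem:isotopy} applies with $b=n^{-3A}$. It gives a homeomorphism between the nodal domains of $X$ and of $g$. For later use, note that its flow has speed at most $1$, and negligible speed on $\Omega^-$.
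\end{proof}

The following lemma is the reason why \eqref{eq:overlap} is required for every $y$. In the rest of this subsection $X_0$ is fixed.

\begin{lemma}\label{lem:tilt}
Let $u\in\prod_iE_i$, $a>0$, and let $\mathcal I$ be a family of index sets of a cluster sum. Assume that for each $I\in\mathcal I$ we are given $h_I\in E_I$ with $P_ih_I=u_i$ for $i\in I$, and $\|h_I\|\le a$. Then
\[
\sum_{I\in\mathcal I}\E\bigl[\nu_I\cosh(\langle Y,h_I\rangle/a)\bigr]\le2\sup_y\sum_{I\in\mathcal I}\nu_I(y).
\]
In particular, $\sum_{I\in\mathcal I}\E\bigl[\nu_I\,|H_q(\langle Y,h_I\rangle;\|h_I\|^2)|\bigr]\le C_q\,a^q\sup_y\sum_{I\in\mathcal I}\nu_I(y)$.
\end{lemma}

\begin{proof}
With $y=(P_iY)$, the Cameron--Martin formula gives
\[
\E\bigl[\nu_I(y)e^{\pm\langle Y,h_I\rangle/a}\bigr]=e^{\|h_I\|^2/(2a^2)}\,\E[\nu_I(y\pm u/a)].
\]
The shift on the right does not depend on $I$, so we can sum inside the expectation. For the second claim, use $|H_q(x;v)|\le C_qa^q\cosh(x/a)$ for $v\le a^2$.
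\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chaos}]
Take $u\in\prod_iE_i$, put $|u|^2=\sum_i\|u_i\|^2$, and let $h_I$ be as in \eqref{eq:hI}. By \eqref{eq:overlap}, $\sum_I\nu_I(y)\|h_I\|^2\le2n^\eps|u|^2$ for every $y$. So the sets with $a/2<\|h_I\|\le a$ have total weight at most $\min(\fm,8n^\eps|u|^2/a^2)$. Summing Lemma \ref{lem:tilt} over dyadic $a\le4|u|$, we get
\begin{equation}\label{eq:AKN}
\Bigl|\sum_I\E[\nu_I\langle Y,h_I\rangle]\Bigr|\lesssim\sqrt{n^\eps\fm}\,|u|,\qquad
\Bigl|\sum_I\E\bigl[\nu_IH_2(\langle Y,h_I\rangle;\|h_I\|^2)\bigr]\Bigr|\lesssim\ell\,n^\eps|u|^2 .
\end{equation}
For $u_i=P_ih$, conditioning the $I$th term on $P_IY$ shows that the left sides are $|\langle T_1,h\rangle|$ and $|\langle T_2,h^{\otimes2}\rangle|$. The first two bounds now follow from Theorem \ref{thm:interp}(iii).

For the third bound write $P_IY=\sum_{i\in I}\zeta_i^I(Y)$, where $\zeta_i^I:V\to E_i$ is linear of norm at most $\sqrt2$. Note that $\langle Y,h_I\rangle=\sum_{i\in I}\langle\zeta_i^I,u_i\rangle$. We have $T_3=\sum_{i,j,l}T_{ijl}$, where
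\[
T_{ijl}:=\sum_{I\ni i,j,l}\E\bigl[\nu_I\,\wick{\zeta_i^I\otimes\zeta_j^I\otimes\zeta_l^I}\bigr]\in E_i\otimes E_j\otimes E_l .
\]
Put $T_{(i)}:=\sum_{j,l}T_{ijl}$. We claim that
\begin{equation}\label{eq:twobounds}
\sum_i\|T_{(i)}\|^2\lesssim n^\eps\fm,\qquad\max_i\sum_{j,l}\|T_{ijl}\|\le n^{2\eps}m^2 .
\end{equation}
Write $Y=(Y_1+Y_2)/\sqrt2$ with independent standard $Y_1,Y_2$, and let $\mu_i:=\sum_{I\ni i}\E[\nu_I\zeta_i^I(Y_2)\,|\,Y_1]$. Given $Y_1$, we have a cluster sum in $Y_2$ with the same mass. The first inequality in \eqref{eq:AKN} thus gives $\sum_i\|\mu_i\|^2\lesssim n^\eps\fm$. Since $T_{(i)}=2^{3/2}\E[\mu_i\otimes\wick{Y_1^{\otimes2}}]$, Bessel's inequality proves the first claim. Next, apply Lemma \ref{lem:tilt} with $u$ equal to a basis vector of $E_j$ at the index $j$, and zero elsewhere. Since $\dim E_j\le\ell^C$, it shows that $\sum_j\sum_{I\ni j}\E[\nu_I\|\zeta_j^I\|^3\mathbf 1_{\{\|\zeta_j^I\|>\ell^{C'}\}}]$ is negligible for $C'$ large. The second claim then follows from \eqref{eq:overlap} and $|I|\le m$.

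Now split $\|T_3\|^2=\sum_{i,i'}\langle T_{(i)},T_{(i')}\rangle$ along a $D$-partition. For each cell $\Delta$ we have $\|\sum_{x_i\in\Delta}P_i\|_\op\le\ell^CD$, by Lemma \ref{lem:local}(a) and \eqref{eq:sogge}. So the pairs in adjacent cells contribute at most $\ell^CD\sum_i\|T_{(i)}\|^2$. For the other pairs, let $\rho_1>D,\rho_2,\rho_3$ be the distances from $x_i,x_j,x_l$ to $x_{i'},x_{j'},x_{l'}$. By Lemma \ref{lem:local}(c), $|\langle T_{ijl},T_{i'j'l'}\rangle|$ is at most $\ell^C\|T_{ijl}\|\|T_{i'j'l'}\|$ times
\[
\prod_{p=1}^3(1+\rho_p)^{-(d-1)/2}\le D^{-(d-4)/2}\sum_{p=1}^3(1+\rho_p)^{-d-1/2}.
\]
The last kernel is summable over $Z$, and $\|T_{ijl}\|$ is symmetric in its indices. By \eqref{eq:twobounds}, these pairs contribute at most $n^{C\eps}|S|m^4D^{-(d-4)/2}$.
\end{proof}

\subsection{Proof of the main result}
When $\eta>1/n$, only small sets of blocks are known to be free. We then need to remove the domains that meet too many blocks, by a rule which depends only on $X$. For a nodal domain $\cC$ of $X$ and $L\ge1$, define
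\[
s_z(\cC):=\max\Bigl\{\rho(z,\cC),\frac{\beta_z(X)}{\eta\ell^2}\Bigr\},\qquad
F_{\eta,L}:=\sum_\cC\varphi(\cC)\prod_{z\in Z}\Bigl(1-\frac{e^{-s_z(\cC)}}L\Bigr).
\]

\begin{lemma}\label{lem:marks}
Let $\eta'=(1-\ell^{-2})\eta$ and $L\le L'\le2L$. There are a random element $\vartheta$, independent of $(X_0,Y)$, and functionals $G_0,G_1,G_2$ of $(X,\vartheta)$ with values in $[0,F]$, such that
\[
F_{\eta,L}=\E[G_0\,|\,X],\qquad F_{\eta',L'}-F_{\eta,L}=\E[G_1-G_2\,|\,X].
\]
W.h.p., each $G_p$ equals a function of $(X_0,\vartheta)$ bounded by $Cn^d$, plus a cluster sum of order at most $\ell^3L$ determined by $(X_0,\vartheta)$. For $p=1,2$, its mass satisfies $\E[\fm]\le n^{2\eps}\eta n^d/L$.
\end{lemma}

\begin{proof}
Let $\vartheta_z\ge0$, $z\in Z$, be i.i.d. with $\PP(\vartheta_z>x)=e^{-x}/L$ for $x\ge0$. Call $\cC$ \emph{marked} if $s_z(\cC)<\vartheta_z$ for some $z$. Define an independent second marking with the parameters $\eta',L'$. Let $G_0$ be the weight of the domains without first mark. Let $G_1$ be the weight of those with a first mark but no second mark, and $G_2$ the weight of those with a second mark but no first mark. The two identities follow.

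We may assume that all $\vartheta_z\le\ell^2$ and $|\beta_z(X)-\beta_z(X_0)|\le C\eta\ell$. Then only the points of
\[
\Gamma:=\{z:\vartheta_z>0,\ \beta_z(X_0)\le(\vartheta_z+1)\eta\ell^2\}\subset S
\]
can produce a first mark. Repeat the proof of Proposition \ref{prop:repr}, adding to $\Omega^-$ the balls $B(z,\vartheta_z+2)$, $z\in\Gamma$, and the analogous balls for the second marking. Mark the domains of $g_y$ by the same rules, using only these points $z$. The marks of a domain $\cC$ depend only on $(y_i)_{i\in I(\cC)}$.

On $\Omega^-$, both the speed of the flow from $X$ to $g$ and $|g-X|_1$ are negligible. So corresponding domains have the same marks, unless some positive $\vartheta_z$ is within $n^{-2A}$ of some $s_z(\cC)$, or similarly for the second marking. Since $\vartheta$ is independent of $X$, this has probability $O(n^{2d-2A})$.

To bound the order, condition on $X$ and put $w(\cC):=\sum_ze^{-s_z(\cC)}/L$. Passing to $\eta'$ changes each $s_z\le\ell^2$ by at most $2$, so the corresponding quantity $w'(\cC)$ is comparable to $w(\cC)$, up to a negligible term. The probability of having no first mark is at most $e^{-w(\cC)}$, and similarly for the second. So w.h.p. every domain counted by some $G_p$ has $w,w'\lesssim\ell^2$. Such a domain is within distance $3$ of $O(\ell^2L)$ points of $S_0$, since these points have $s_z\le3$. A point $z\in\Gamma$ with $\rho(z,\cC)\le\vartheta_z+4$ satisfies $\vartheta_z>0$ and $\vartheta_z\ge s_z(\cC)-4$. These events are independent, with total probability at most $e^4w(\cC)$. So only $O(\ell^2)$ of them occur, outside an event of negligible probability. The same holds for the second marking. Hence the corresponding domain of $g$ has $|I|\le\ell^3L$, and we may discard all larger index sets.

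Finally, the index set of a domain with a first mark includes a block that meets $\Gamma$. So the mass for $G_1$ is at most $n^\eps|\Gamma|$, whose expectation is at most $n^\eps\E|S|/L$. The same holds for $G_2$, and we conclude by \eqref{eq:sizeS}.
\end{proof}

Proposition \ref{prop:chaos} and Remark \ref{rem:errors} apply for each value of $\vartheta$. By Jensen's inequality, the resulting $L^2$ bounds pass to the averages over $\vartheta$.

\begin{proof}[Proof of Theorem \ref{thm:main} and of the upper bound in Theorem \ref{thm:var}\textnormal{(i)}]
We take $\tau=\eta$, and first estimate the smoothing error. If $n^{-10d}\le\tau\le n^{-1-\eps}$, all sets of blocks are free. Propositions \ref{prop:repr} and \ref{prop:chaos} and \eqref{eq:sizeS} give $a_1(F^\varphi,\tau)\le n^{d+C\eps}/\tau$. By monotonicity, $a_1(F^\varphi,\tau)\le n^{d+1+C\eps}$ for all larger $\tau$. For $\tau=n^{-10d}$, the set $S$ is empty with probability $1-O(n^{-8d})$. By Proposition \ref{prop:repr}, we get
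\begin{equation}\label{eq:tiny}
\E\bigl|F^\varphi-\sT_\tau F^\varphi(X_0)\bigr|^2=o(1)\qquad\text{for }\tau=n^{-10d}.
\end{equation}
Hence \eqref{eq:energy} gives, for all $\tau\le1$,
\begin{equation}\label{eq:smootherr}
\E\bigl|F^\varphi-\sT_\tau F^\varphi(X_0)\bigr|^2\le n^{C\eps}\bigl(n^{d-1}+\tau^2n^{d+1}\bigr).
\end{equation}
For $\tau=1$ this is the upper bound in Theorem \ref{thm:var}(i).

We now find $\tau$ and a smooth $\Phi$ such that
\begin{equation}\label{eq:goal}
\bigl\|F^\varphi-\Phi(X_0)\bigr\|_{L^2}+\bigl(\E\|\nabla^2\Phi(X_0)\|_\op^2\bigr)^{1/2}\le\delta_n:=n^{d/2-1/7+C\eps}.
\end{equation}

\emph{Case $d\ge5$.} Take $\tau=\eta=n^{-1-\eps}$ and $\Phi=\sT_\tau F^\varphi$. The first term is at most $n^{(d-1)/2+C\eps}$, by \eqref{eq:smootherr}. The second is at most $n^{2+C\eps}$, by Proposition \ref{prop:chaos}.

\emph{Case $d=4$.} Take $\tau=\eta=n^{-6/7}$, $L=n^{-2\eps}\eta^{-3/2}$ and $\Phi=\sT_\tau F_{\eta,L}$. Sets of at most $\ell^3L$ blocks are free. By Lemma \ref{lem:marks} and Proposition \ref{prop:chaos}, the second term is at most $n^{1+C\eps}/\eta=n^{13/7+C\eps}$. Moreover,
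\[
0\le F^\varphi-F_{\eta,L}\le L^{-1}\sum_z\sum_\cC e^{-s_z(\cC)} .
\]
The terms with $s_z>\ell^2$ are negligible. W.h.p. the other terms have $z\in S$, and there are at most $n^\eps$ of them for each $z$, by Lemma \ref{lem:complexity}. Theorem \ref{thm:interp} gives $|S|\lesssim\tr\sum_iP_i\lesssim n^\eps\eta n^4$. Thus
\[
\|F^\varphi-F_{\eta,L}\|_{L^2}\le n^{4+C\eps}\eta^{5/2}=n^{13/7+C\eps}.
\]
The error coming from \eqref{eq:smootherr} is $n^{23/14+C\eps}$, which is smaller. This proves \eqref{eq:goal}.

Let $\sigma_n^2=\Var(F^\varphi)$. We may assume that $\delta_n\le\sigma_n$, since $W_2(\widetilde F^\varphi,N)\le2$. The standard deviation of $\Phi(X_0)$ is within $\delta_n$ of $\sigma_n$. So \eqref{eq:goal} and Lemma \ref{lem:gauss} give $W_2(\widetilde F^\varphi,N)\lesssim\sqrt{\delta_n/\sigma_n}$. As $\eps$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Proof of the variance lower bound}
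We will test $F$ against a sum of Hermite polynomials of high degree, evaluated at saddles where two small domains are about to merge. The contribution of the large domains is controlled by the next lemma, which does not use interpolation.

\begin{lemma}\label{lem:explore}
Let $W\subset M$ be deterministic and $1$-separated, and let $U:=\sum_{w\in W}H_q(Y(w))$, with $q$ large depending on $\eps$. Let $u_1,\dots,u_m\in V$ be orthonormal, where $u_j$ is a function of $\langle Y,u_1\rangle,\dots,\langle Y,u_{j-1}\rangle$. If $\mathcal G$ is generated by all the $\langle Y,u_j\rangle$, then
\[
\bigl\|\E[U\,|\,\mathcal G]\bigr\|_{L^2}\le n^{C\eps}m^{14/15}.
\]
\end{lemma}

\begin{proof}
The variables $\langle Y,u_j\rangle$ are i.i.d. standard Gaussian. Realize them as the unit increments of a Brownian motion $b$ on $[0,m]$, and put
\[
\xi_w(t):=\int_0^tu_{\lceil s\rceil}(w)\,db_s,\qquad v_w(t):=\int_0^tu_{\lceil s\rceil}(w)^2ds\le1,\qquad c_w:=qH_{q-1}(\xi_w;v_w).
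\]
We have $\E[U|\mathcal G]=\sum_wH_q(\xi_w(m);v_w(m))$. By It\^o's formula,
\begin{equation}\label{eq:QV}
\bigl\|\E[U|\mathcal G]\bigr\|_{L^2}^2=\E\int_0^m\Bigl\langle u_{\lceil t\rceil},\sum_wc_w(t)k_w\Bigr\rangle^2dt .
\end{equation}
Each $\xi_w$ is a Brownian motion run with the clock $v_w$. So, outside an event of negligible probability, $|\xi_w(t)-\xi_w(s)|\le\ell\,|v_w(t)-v_w(s)|^{1/2}+n^{-A}$ for all $w,s,t$. The exceptional event contributes negligibly to \eqref{eq:QV}, since the $c_w(t)$ have bounded moments. We estimate the integral pathwise on the good event.

Let $W':=\{w:v_w(m)\ge n^{-\eps}\}$. For $q$ large we have $|c_w|\le n^{-A}$ for $w\notin W'$, and these points can be ignored. Let $P$ be the projection onto the span of the $u_j$, and let $K'$ be the matrix of $K$ on $W'$. By \eqref{eq:decay},
\[
n^{-\eps}|W'|\le\tr\Bigl(P\sum_{w\in W'}k_w\otimes k_w\Bigr)\le\sqrt m\,\|K'\|_{\rm HS}\lesssim\sqrt m\,|W'|^{\frac{d+1}{2d}} .
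\]
Thus $|W'|\lesssim(n^{2\eps}m)^{d/(d-1)}$. Splitting $K'$ along a $D$-partition, \eqref{eq:sogge} and \eqref{eq:decay} give $\|K'\|_\op\lesssim D+|W'|D^{-(d-1)/2}$. Optimizing in $D$, we get $\|K'\|_\op\lesssim|W'|^{2/(d+1)}$.

Put $\psi(t):=\sum_{w\in W'}c_w(t)k_w$, so that $\psi(0)=0$. Since $|c_w(t)-c_w(s)|^2\le\ell^C|v_w(t)-v_w(s)|+n^{-A}$, any family of at most $m$ non-overlapping intervals $[s_p,t_p]$ satisfies
\[
\sum_p\|\psi(t_p)-\psi(s_p)\|^2\le\Xi:=\ell^C\|K'\|_\op|W'|\le n^{C\eps}m^{\frac{d(d+3)}{d^2-1}} .
\]
As in the Rademacher--Menshov inequality, write $t^{(p)}:=2^p\lfloor2^{-p}t\rfloor$ and
\[
\psi(t)=\bigl(\psi(t)-\psi(t^{(0)})\bigr)+\sum_{0\le p\le\log_2m}\bigl(\psi(t^{(p)})-\psi(t^{(p+1)})\bigr).
\]
The squared norm of the first term has integral at most $\Xi$. On a dyadic interval of length $2^{p+1}$, the $p$th term vanishes on the left half, and on the right half it equals the increment of $\psi$ over the left half. By Bessel's inequality for the $u_j$, its squared scalar product with $u_{\lceil t\rceil}$ has integral at most $\Xi$. So the integral in \eqref{eq:QV} is $O(\ell^2\Xi)$. Finally, $d(d+3)/(d^2-1)\le28/15$ for $d\ge4$.
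\end{proof}

We also need a model for the merging of two domains. It is constructed in Appendix \ref{app:saddle}.

\begin{lemma}\label{lem:saddle}
There are $r_0\in(0,\frac14)$, $\delta>0$, a ball $\mathbb B\subset\R^d$ centered at $0$ and a function $h_*$ with the following properties.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Every smooth $f$ with $\|f-h_*\|_{C^2(\mathbb B)}\le\delta$ has exactly one critical point $w_f$ with $|w_f|\le r_0$. It satisfies $|w_f|\le r_0/2$ and is uniformly non-degenerate.
\item When $f(w_f)$ increases through $0$, the effect of this critical point is to merge two distinct positive nodal domains contained in $\mathbb B$. It does not merge or split any other domain.
\item For fixed $c>0$, in normal coordinates at any point of $M$, the event $\|X_0-h_*\|_{C^2(\mathbb B)}\le\delta/2$, $|X_0(w_{X_0})|\le c\eta$ has probability $\gtrsim\eta$.
\end{enumerate}
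\end{lemma}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:var}]
Take $\varphi\equiv1$ and $\tau=\eta=n^{-\kappa}$, with $\kappa$ arbitrarily small. We will show that $\Var(F)\gtrsim\eta n^d$. Put $R:=\eta^{-1/(2d)}$. Choose $\eps$ much smaller than $\kappa$, and then a large odd $q$. Since $H_{q-1}(0)\ne0$, we can fix $c>0$ such that $H_{q-1}$ has no zero in $[-c,c]$.

Call $z\in Z$ \emph{good} if the event of Lemma \ref{lem:saddle}(c) holds at $z$, and $|X_0|_1(x)>\eta\ell^5$ whenever $r_0\le\rho(x,z)\le R$. By Lemma \ref{lem:smallball} with $p=2$, the first condition holds without the second with probability at most $\ell^C\eta^2R^d=o(\eta)$. Let $W$ be the set of saddles attached to the good points, with $W=\emptyset$ if the blocks do not exist. It is $1$-separated and $\E|W|\gtrsim\eta n^d$. By \eqref{eq:decay},
\[
U:=\sum_{w\in W}H_q(Y(w))\qquad\text{satisfies}\qquad\E[U|X_0]=0,\quad\E[U^2]\lesssim\E|W| .
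\]
By Cauchy--Schwarz, it suffices to prove $|\E[FU]|\gtrsim\E|W|$. We split the cluster sum of Proposition \ref{prop:repr} as $\Sigma_\le+\Sigma_>$, according to whether $|I|\le R$ or $|I|>R$.

\emph{Large domains.} Given $X_0$, write
\[
\Sigma_>=\sum_i\sum_{m=R,2R,4R,\dots}\phi_{i,m},\qquad\phi_{i,m}:=\sum_{I\ni i,\ m<|I|\le2m}\frac{\nu_I}{|I|}\le\frac{n^\eps}m .
\]
We compute $\phi_{i,m}$ by an exploration. Reveal $y_i$, and stop if the block $i$ is not regular. Otherwise choose a point in each of the at most $n^\eps$ local components meeting $B_i$. For each such point $x$, consider its nodal domain for the field in which all unrevealed $y_j$ are set to zero. If this domain meets no unrevealed $\Omega_j$, it is a domain of $g$. If it does, follow a path in it from $x$ to the first point of an unrevealed $\Omega_j$. The two fields agree along this path, so the true domain of $x$ meets $\Omega_j$. Reveal $y_j$ and repeat. After at most $2m+1$ steps, we either know the domain of $x$, or know that it has $|I|>2m$.

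Thus $\phi_{i,m}$ is determined by at most $n^{2\eps}m$ adaptively chosen coordinates of $Y$. We orthonormalize them and complete them to a sequence of deterministic length. By Lemma \ref{lem:explore}, $|\E[\phi_{i,m}U|X_0]|\le n^{C\eps}m^{-1/15}$. Hence
\[
|\E[\Sigma_>U]|\le n^{C\eps}R^{-1/15}\,\E|S|=o(\eta n^d).
\]

\emph{Small domains.} Fix $w\in W$, attached to $z$, and let $i$ be its block. Then $\Omega_i\subset B(z,5)$, $\chi=1$ on $B(z,1)$, and all other blocks are at distance at least $R/2$. Let $g'$ be the field $g$ with $y_i$ replaced by $0$. For non-empty $J\not\ni i$, let $\nu_J'$ be the number of domains of $g'$ with $I(\cC)\setminus\{i\}=J$ and $|I(\cC)|\le R$, set to zero unless the blocks of $J$ are regular. This is a cluster sum with free index sets. We claim that w.h.p.
\begin{equation}\label{eq:flip}
\Sigma_\le=c_w(X_0)-2\cdot\mathbf 1_{\{g(w_g)>0\}}+\sum_J\nu_J' .
\end{equation}
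Indeed, consider the fields $g'+t(g-g')+s\chi_i$, with $t\in[0,1]$ and $|s|\le C\eta\ell$. Since $z$ is good, their only possible critical zeros are the saddle near $w$ and its antipode. The critical value at the saddle is increasing in $s$ and changes sign. So we can pass from $g'$ to $g$ with at most one transversal crossing of the value zero. Away from the crossing, Lemma \ref{lem:isotopy} gives homeomorphisms supported in $\Omega_i$, which preserve the index sets. At the crossing, by Lemma \ref{lem:saddle}(b), two domains with index set $\{i\}$ merge or split near $w$, and likewise near $-w$. This proves \eqref{eq:flip}.

By \eqref{eq:hI} and Lemma \ref{lem:local}(c), every $J$ above has $\|P_Jk_w\|^2\le\ell^CR^{2-d}\le1/R$. Lemma \ref{lem:tilt} gives
\[
\Bigl|\sum_J\E[\nu'_JH_q(Y(w))\,|\,X_0]\Bigr|\lesssim R^{-q/2}n^{d+1}=o(1).
\]
Next, $g(w_g)=X_0(w)+\eta Y(w)+O(\eta^2\ell^2)$ when $\|Y\|_{C^2}\le\ell$. With $\alpha=X_0(w)/\eta\in[-c,c]$, we get
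\[
\E\bigl[\mathbf 1_{\{g(w_g)>0\}}H_q(Y(w))\,\big|\,X_0\bigr]=(2\pi)^{-1/2}e^{-\alpha^2/2}H_{q-1}(-\alpha)+o(1).
\]
The main term has a fixed sign and is bounded away from zero. Summing over $w$ gives $|\E[\Sigma_\le U]|\gtrsim\E|W|$, which concludes the proof.
\end{proof}

\subsection{Proof of the variance upper bound in high dimension}

\begin{proof}[Proof of Theorem \ref{thm:var}\textnormal{(ii)}]
The first chaos of $F$ vanishes because $F$ is even. The second is a rotation invariant quadratic polynomial, hence a multiple of $\|X\|^2-\dim V$, by irreducibility of $V$. It vanishes because $F$ is a function of $X/\|X\|$, which is independent of $\|X\|$. By \eqref{eq:energy} and \eqref{eq:tiny},
\[
\Var(F)=o(1)+\int_{n^{-10d}}^1s^5a_3(F,s)\,ds .
\]
So it suffices to show, for $\eps$ much smaller than $\kappa$ and all $s$ in this range, that
\begin{equation}\label{eq:a3}
s^6a_3(F,s)\le n^{d+10\kappa+C\eps}.
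\end{equation}
Let $\eta_j:=(1-\ell^{-2})^jn^{-\kappa}$, $L_j:=\eta_j^{-10}$ and $F_{(j)}:=F_{\eta_j,L_j}$, with $\varphi\equiv1$. Let $j_*=O(\ell^3)$ be the first index with $\eta_j\le n^{-d}$. Then
\[
F=F_{(0)}+\sum_{j<j_*}\bigl(F_{(j+1)}-F_{(j)}\bigr)+\bigl(F-F_{(j_*)}\bigr).
\]
Since $\sqrt{a_3(\cdot,s)}$ is a seminorm, we may prove \eqref{eq:a3} for each term. The last term is bounded by $Cn^{2d}/L_{j_*}\le1$, which is enough.

As $d\ge22$, sets of at most $\ell^3L_j$ blocks are free at the level $\eta_j$. Apply Lemma \ref{lem:marks} and Proposition \ref{prop:chaos} with $\tau=s\le\eta_j$ and $D=\eta_j^{-5}$. Using \eqref{eq:sizeS} and $(d-4)/2\ge9$, we get
\[
s^6a_3\bigl(F_{(j+1)}-F_{(j)},s\bigr)\le n^{d+C\eps}\bigl(\eta_j^{-5}\eta_j^{11}+\eta_j\,\eta_j^{-40}\eta_j^{45}\bigr)=2n^{d+C\eps}\eta_j^6 .
\]
For $s\ge\eta_j$, the monotonicity of $a_3$ gives the bound $2n^{d+C\eps}$. For $F_{(0)}$ the argument is the same, except that the bound on the mass is larger by the factor $L_0=n^{10\kappa}$. This proves \eqref{eq:a3}.
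\end{proof}

\appendix

\section{Local subspaces, stability and normal approximation}\label{app:lemmas}

\begin{proof}[Proof of Lemma \ref{lem:local}]
(a) Each angular harmonic occurs at most once in $V$, which gives the dimension bound. Let $h\in V$ be a product with angular degree $l<J$ and radial factor $f(r)$. Then $u=f\sin^{(d-1)/2}(r/n)$ solves $u''+bu=0$, where
\[
b(r)=\Bigl(1+\frac{d-1}{2n}\Bigr)^2-\frac{(l+\frac{d-1}2)(l+\frac{d-3}2)}{n^2\sin^2(r/n)} .
\]
Let $r_1=C_1J$ with $C_1$ large. If $2r_1\ge\pi n/2$, then $B(x,2r_1)=M$ and the claim is trivial. Otherwise $b$ is increasing and $b\asymp1$ on $[r_1,\pi n/2]$. There $u^2+u'^2/b$ decreases and $bu^2+u'^2$ increases, so the integrals of $u^2$ over unit intervals are all comparable. By antipodal symmetry, $\int_Mh^2\lesssim(n/J)\int_{B(x,2r_1)}h^2$. This proves (a), because products with orthogonal angular factors are orthogonal on every ball centered at $x$.

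(b) The function $h-P_x^Jh$ vanishes to order $J$ at $x$. Along a unit speed geodesic through $x$, it is a trigonometric polynomial with frequencies in $[-1,1]$, bounded by $\|h\|$. By Bernstein's inequality and Taylor's formula, it is at most $\|h\|r^J/J!\le2^{-J}\|h\|$ at distance $r\le J/6$. The derivatives are bounded by elliptic regularity.

(c) By (a), $\tr(P_x^JP_y^J)\lesssim\int_{B(x,CJ)}\int_{B(y,CJ)}K^2$. We conclude by \eqref{eq:decay}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:smallball}]
On the event in question, each $2U_i$ contains a ball of radius $\beta$ on which $|sX|_1\le C\beta\ell$. So the set of $(x_i)\in\prod2U_i$ where all these inequalities hold has volume at least $(c'\beta^d)^p$. Its expected volume is at most $(C\beta\ell)^{(d+1)p}$, and Markov's inequality gives the bound.

For $p=1$ the covariance matrix is diagonal, with entries $\asymp1$. Distant balls are handled by \eqref{eq:decay}. For two points at bounded distance we use the convergence to Berry's model, where the matrix is non-degenerate. Indeed, let $x\ne0$ and let $a_1,a_2$ be affine, with $a_1(\omega)+a_2(\omega)e^{i\omega\cdot x}=0$ on $\mathbb S^{d-1}$. Separating the parts which are even and odd in the directions orthogonal to $x$, we get $a_1=a_2=0$, because $1,t,e^{i|x|t},te^{i|x|t}$ are linearly independent on $[-1,1]$.
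\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:isotopy}]
Let $\zeta(x,t)\in[0,1]$ be smooth, equal to $1$ near the zeros of $f_t$, and supported where $|\nabla f_t|>b/2$. In the second case, we also require $|g-f|<|\nabla f_t|$ on its support. Along the flow of $-\zeta(g-f)\nabla f_t/|\nabla f_t|^2$, the derivative of $f_t$ is $(1-\zeta)(g-f)$, which vanishes near the zeros. So the sign of $f_t$ is constant along each trajectory.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:complexity}]
Start from a point of $B(x,r)$ where $f>0$, and follow the gradient at unit speed. We have $|\nabla f|\ge\beta/2$ as long as $f\le\beta/2$, so we reach $\{f\ge\beta/2\}$ within $B(x,r+1)$. Cover this ball by $O(r^d(1+a/\beta)^{d/k})$ coordinate cubes inside $B(x,r+2)$, on each of which $f$ is within $\beta/8$ of a polynomial $p$ of degree less than $k$. In each cube, $\{p\ge\beta/4\}$ has $O_k(1)$ components \cite{Mil64}. This set contains $\{f\ge\beta/2\}$ and is contained in $\{f>0\}$. This bounds the number of positive components, and the same argument applies to $-f$.
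\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gauss}]
Write $X_0=\mathsf B_{s_0}$, where $\mathsf B$ is a Brownian motion in $V$ and $s_0\le1$. The martingale $\E[\Phi(X_0)|\mathsf B_s]$ has quadratic variation $\mathcal Q=\int_0^{s_0}u_s^2\,ds$, where $u_s=\|\E[\nabla\Phi(X_0)|\mathsf B_s]\|$, and $\E[\mathcal Q]=\sigma^2$. By the Gaussian Poincar\'e inequality and Jensen's inequality, $\Var(u_s)\le\delta^2$. If $u_s'$ is an independent copy, then
\[
\E\bigl|u_s^2-\E[u_s^2]\bigr|\le\|u_s-u_s'\|_{L^2}\|u_s+u_s'\|_{L^2}\le3\delta\|u_s\|_{L^2}.
\]
Integrating, $\E|\mathcal Q-\sigma^2|\le3\delta\sigma$. By the Dambis--Dubins--Schwarz theorem, $\Phi(X_0)-\E[\Phi(X_0)]=b_{\mathcal Q}$, where $b$ is a real Brownian motion for which $\mathcal Q$ is a stopping time. We conclude since $\E|b_{\mathcal Q}-b_{\sigma^2}|^2=\E|\mathcal Q-\sigma^2|$.
\end{proof}

\section{A model saddle and proof of Lemma \ref{lem:saddle}}\label{app:saddle}

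The radial function $j$ satisfies $j''+\frac{d-1}rj'+j=0$ and $j(0)=1$. Let $t_1$ be its first zero and $t_2>t_1$ its first local minimum. Then $j'(t_1)<0$, and $j<0$ on $(t_1,t_2]$. Since $j^2+j'^2$ is strictly decreasing, we have $|j(r)|<|j(t_2)|$ for $r>t_2$. Put
\[
p:=(t_1,0,\dots,0),\qquad h_*(x):=j(|x-p|)+j(|x+p|).
\]
Let $\mathcal D$ be the union of the two Euclidean balls of radius $t_2$ centered at $\pm p$, and let $\mathbb B$ be a ball containing a neighborhood of $\overline{\mathcal D}$. Then $h_*<0$ on $\partial\mathcal D$, and on $\overline{\mathcal D}\cap\{x_1=0\}$ except at the origin. At the origin $h_*$ and $\nabla h_*$ vanish, and the Hessian is diagonal, with
\[
\partial_1^2h_*(0)=-2(d-1)j'(t_1)/t_1>0,\qquad\partial_i^2h_*(0)=2j'(t_1)/t_1<0\quad(i\ge2).
\]
This gives (a), for $r_0$ and then $\delta$ small enough.

For such $f$ we still have $f<0$ on $\partial\mathcal D$. The restriction of $f$ to the hyperplane $\{x_1=(w_f)_1\}$ is strictly concave near its maximum point $w_f$, and negative on the rest of the hyperplane in $\overline{\mathcal D}$. So, if $f(w_f)\le0$, no positive domain inside $\mathcal D$ crosses this hyperplane. By the Morse lemma, the positive set near $w_f$ has two components when $f(w_f)$ is slightly negative, and one when it is slightly positive. The two components lie on opposite sides of the hyperplane, since $\partial_1^2f(w_f)>0$. The negative set near $w_f$ stays connected, because $d\ge3$. This proves (b).

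For (c), let $z$ be the center of the coordinates, and write $X_0=\zeta k_z+X^\perp$ with $\zeta=X_0(z)$ independent of $X^\perp$. The field $X^\perp$ converges in law in $C^2(\mathbb B)$ to Berry's model conditioned to vanish at $0$. The Cameron--Martin space of the latter contains $h_*$. So, for any fixed small $\delta'>0$, the event $\|X^\perp-h_*\|_{C^2(\mathbb B)}<\delta'$ has probability bounded below. On this event, the critical value is $O(\delta')$ at $\zeta=0$, and its derivative in $\zeta$ is $k_z(w_{X_0})\in[\frac12,1]$ for $|\zeta|\le C\delta'$. Hence it lies in $[-c\eta,c\eta]$ for all $\zeta$ in a subinterval of length at least $c\eta$. This proves (c). \qed

\end{document}
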